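\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title[Marked length spectrum rigidity for CAT(0) surfaces]{Marked length spectrum rigidity for CAT(0) surfaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Mcat}{\mathscr{M}_{cat}(S)}
\newcommand{\Mncp}{\mathscr{M}_{ncp}(S)}
\newcommand{\Mlip}{\mathscr{M}_{Lip}(S)}

\begin{document}

\begin{abstract}
We prove marked length spectrum rigidity for all locally CAT(0) metrics on a closed orientable surface of genus at least two, with no restriction on their singularities. More generally, such a metric is the unique minimizer of Hausdorff area among Lipschitz length metrics with the same marked length spectrum. It follows that one of the two metrics need only be almost everywhere Riemannian and free of conjugate points. No condition on strips is required.
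\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed, connected, orientable surface of genus at least two, and let $d$ be a length metric inducing its topology. The \emph{marked length spectrum} $l_d$ records, for each $\gamma\in\pi_1(S)$, the least length of a closed curve in the free homotopy class of $\gamma$. In nonpositive curvature, $l_d$ is known to determine $d$ among metrics which are smooth away from finitely many cone points. This suggests the following question.

\begin{ques}
Is every nonpositively curved metric on $S$, however singular, determined by its marked length spectrum? Within how large a class of metrics?
\end{ques}

We work with three classes. Let $\Mcat$ be the set of locally CAT(0) length metrics on $S$. Such a metric may have a dense set of cone points, and its curvature may be concentrated on curves or on a fractal. Let $\Mlip$ be the set of \emph{Lipschitz metrics}: length metrics $d$ for which $(S,d)$ is bi-Lipschitz homeomorphic to a smooth Riemannian surface. This class contains all continuous Riemannian and reversible Finsler metrics. A Lipschitz metric has a tangent norm at almost every point. Let $\Mncp$ be the set of Lipschitz metrics whose tangent norm is Euclidean almost everywhere and which have \emph{no conjugate points}, in the sense that any two points of the universal cover are joined by only one shortest path. We will see in \S\ref{sec:geod} that
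\[ \Mcat\subset\Mncp\subset\Mlip. \]
Write $\Area(d)$ for the two-dimensional Hausdorff measure of $(S,d)$, normalized to agree with Riemannian area. Our main result is the following.

\begin{theorem}\label{main}
Let $d_0\in\Mcat$ and $d\in\Mlip$, and suppose that $l_d=l_{d_0}$. Then $\Area(d)\geq\Area(d_0)$. Equality holds if and only if there is an isometry $(S,d)\to(S,d_0)$ isotopic to the identity.
\end{theorem}

Nothing is assumed here about the curvature or the geodesics of $d$. In the absence of conjugate points the two areas are automatically equal, which gives:

\begin{theorem}\label{ncp}
Let $d_0\in\Mcat$ and $d\in\Mncp$, and suppose that $l_d=l_{d_0}$. Then there is an isometry $(S,d)\to(S,d_0)$ isotopic to the identity.
\end{theorem}

\begin{corollary}\label{cat}
Two locally CAT(0) metrics on $S$ with the same marked length spectrum differ by an isometry isotopic to the identity.
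\end{corollary}

The closest earlier result is due to Constantine \cite[Theorem 1]{Con}. There both metrics are Riemannian away from finitely many cone points of angle $>2\pi$, one is nonpositively curved, and the other has no conjugate points. The second metric is also required to give zero volume to the vectors tangent to strips of geodesics. The first of these metrics lies in $\Mcat$. The second lies in $\Mncp$: a neighborhood of a cone point is bi-Lipschitz to a disc, and shortest paths in the universal cover are unique by \cite[Prop.~2.4]{Con}. So Theorem \ref{ncp} removes the condition on strips, and it also removes the restriction to finitely many singular points, for both metrics.

The rigidity problem goes back to Burns and Katok \cite{BK}. Otal \cite{Ota90} and Croke \cite{Cro} solved it for negatively curved surfaces. Fathi \cite{Fat} and Croke, Fathi and Feldman \cite{CFF} treated smooth nonpositive curvature, allowing the second metric to be any metric without conjugate points. Cone points were introduced by Hersonsky and Paulin \cite{HP} in negative curvature, and by Duchin, Leininger and Rafi \cite{DLR} and Bankovic and Leininger \cite{BL} for flat metrics. Butt \cite{But} carried out Otal's argument for limits of smooth metrics of pinched negative curvature. Mart\'inez-Granado and Thurston \cite{MT} study which length functions on curves come from geodesic currents.

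Two other lines of work are related to ours, and neither is contained in it. Guillarmou, Lefeuvre and Paternain \cite{GLP} proved rigidity among smooth metrics with Anosov geodesic flow, which may have some positive curvature. Croke and Dairbekov \cite{CD} showed for negatively curved metrics that $l_d\geq l_{d_0}$ implies $\Area(d)\geq\Area(d_0)$, with equality only for isometric metrics. Cossarini and Sabourau \cite{CS} recently extended the inequality to smooth Finsler metrics and Holmes--Thompson area, when $d_0$ is Anosov. They also construct nontrivial Finsler deformations preserving the marked length spectrum, so equality of the spectra alone does not give an isometry in Theorem \ref{main}.

The proof uses no geodesic flow, and it never locates the singular points. In \S\ref{sec:geod} we show that $d$ and $d_0$ have matching families of horofunctions, using Morse's crossing arguments \cite{Mor} and Otal's way of reading cross-ratios from lengths \cite{Ota92}. In \S\ref{sec:area} we compare areas by applying Stokes' theorem to polygons formed by differentials of horofunctions. This technique comes from the work of Ivanov \cite{Iva} and Burago and Ivanov \cite{BI} on minimal fillings. In \S\ref{sec:liou} we recover the measure on pairs of crossing geodesics that underlies Bonahon's intersection form \cite{Bon}. In \S\ref{sec:angles} a version of Otal's averaging argument \cite{Ota90} shows that corresponding geodesics cross at equal angles. At this stage \cite{CFF} and \cite{Con} define an isometry on the curved part of the surface and extend it over the flat part with the exponential map, which is not available to us. Instead we use a circumcenter map, of the kind studied by Biswas \cite{Bis} for M\"obius maps between boundaries. In \S\S\ref{sec:circ}--\ref{sec:isom} we show that equality of angles makes this map an isometry.

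\section{Geodesics and horofunctions for metrics in $\Mlip$}\label{sec:geod}

Fix a hyperbolic metric on $S$. Identify $\tilde S$ with the unit disc, let $\partial$ be its boundary circle, and let $\Gamma=\pi_1(S)$ act by M\"obius maps. Fix $o\in\tilde S$. Every homeomorphism between closed smooth surfaces is isotopic to a diffeomorphism. So, after pulling back by homeomorphisms isotopic to the identity, we may assume that each Lipschitz metric we consider is bi-Lipschitz to the hyperbolic metric via the identity map. A metric and its lift to $\tilde S$ are denoted by the same letter.

\emph{Segments}, \emph{rays} and \emph{lines} are isometrically embedded intervals in $(\tilde S,d)$. This space is proper and Gromov hyperbolic. By the Morse lemma \cite[III.H.1.7]{BH}, segments, rays and lines stay uniformly close to hyperbolic geodesics, so rays and lines have endpoints in $\partial$.

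By Kirchheim's theorems \cite{Kir}, for almost every $x$ there is a norm $N_x$ on $T_x\tilde S=\R^2$ such that
\begin{equation}\label{kirch}
d(y,z)=N_x(y-z)+o(|y-x|+|z-x|)\quad\text{as }y,z\to x,
\end{equation}
and Hausdorff measure is $dA=(\pi/|B_x|)\,dx$, where $B_x$ is the unit ball of $N_x$. We also regard $dA$ as a positive $2$-form.

We need the following known facts about a metric $d_0\in\Mcat$.
\begin{itemize}
\item[(C1)] It is Lipschitz. Indeed, it has bounded integral curvature and no cusps \cite[\S1.3]{CHRT}, and two homeomorphic compact surfaces with these properties are bi-Lipschitz equivalent \cite[Theorem 1]{BeBu}.
\item[(C2)] The space of directions $\Sigma_y$ at any point is a circle of length at least $2\pi$. The angle between two directions is the minimum of $\pi$ and their distance in this circle. See \cite{AZ} or \cite[\S4]{CL}.
\item[(C3)] $(\tilde S,d_0)$ is CAT(0); see \cite[Part II]{BH} for this and what follows. Segments are unique and extend to lines. Two rays meeting at angle $\pi$ form a line. Two lines with the same endpoints bound a flat strip. The angles of a triangle sum to at most $\pi$. There is exactly one ray from $y$ to each $\xi\in\partial$, and its direction depends continuously on $\xi$.
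\item[(C4)] The horofunctions of $d_0$ at $\xi$, defined below, are the Busemann functions of $\xi$, and any two differ by a constant. They are convex, their derivative at $y$ in the direction $v$ is $-\cos\angle_y(v,\xi)$, and the rays to $\xi$ are the only unit speed paths along which they decrease at unit speed.
\end{itemize}
In a CAT(0) space the squared diagonals of a quadrilateral sum to at most the sum of its squared sides. By \eqref{kirch}, the tangent norms of $d_0$ therefore satisfy $N(v+w)^2+N(v-w)^2\leq2N(v)^2+2N(w)^2$. Substituting $v\pm w$ for $v,w$ gives the opposite inequality, so these norms are Euclidean. Thus $\Mcat\subset\Mncp$.

Now let $d\in\Mlip$. A \emph{horofunction at} $\xi\in\partial$ is a locally uniform limit $b=\lim\,(d(\cdot,z_n)-t_n)$, where $z_n\to\xi$ and $t_n\in\R$. It is $1$-Lipschitz. A limit of segments $[x,z_n]$ is a ray from $x$ to $\xi$ along which $b$ decreases at unit speed. We call any such ray a \emph{$b$-ray}.

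Let $b'=\lim\,(d(\cdot,z'_n)-t'_n)$ be a horofunction at $\eta\neq\xi$. The segments $[z_n,z_n']$ all meet a compact set, which can be chosen locally uniformly in $(\xi,\eta)$. Hence
\begin{equation}\label{cdef}
c(b,b'):=\min_{\tilde S}\,(b+b')=\lim\big(d(z_n,z_n')-t_n-t_n'\big).
\end{equation}
The minimum is attained along an entire line from $\eta$ to $\xi$, namely a limit of these segments. We call any line with this property a \emph{$(b,b')$-line}. If the minimum is attained at $x$, then a $b$-ray and a $b'$-ray from $x$ together form a $(b,b')$-line.

\begin{lem}\label{cross}
Let $b_i$ be horofunctions at distinct points $\xi_i$.
\begin{itemize}
\item[(a)] If $\xi_1,\dots,\xi_4$ are in cyclic order, then $c(b_1,b_3)+c(b_2,b_4)\geq c(b_1,b_2)+c(b_3,b_4)$.
\item[(b)] If $\xi_1,\dots,\xi_4$ are in cyclic order and $g_i=b_i(x)-b_i(x')$ for some $x,x'\in\tilde S$, then $\min(g_1,g_3)\leq\max(g_2,g_4)$.
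\item[(c)] Given a compact set $K\subset \tilde S$, every point of $\partial$ lies in an open arc $U$ with the following property. If $\xi_1,\xi_2,\xi_3\in U$ and $\xi_2$ lies between the other two, then $b_1-b_2\leq c(b_1,b_3)-c(b_2,b_3)$ on $K$.
\end{itemize}
\end{lem}

\begin{proof}
(a) A $(b_1,b_3)$-line meets a $(b_2,b_4)$-line at some point $p$. The left side equals $\sum b_i(p)$, which is at least the right side.

(b) Take $b_1$- and $b_3$-rays from $x'$, and $b_2$- and $b_4$-rays from $x$. Since the endpoints are linked, a ray of odd index $i$ meets a ray of even index $j$ at some point $p$. Then $g_i\leq d(x,p)-d(x',p)\leq g_j$.

(c) If $U$ is small, the Morse lemma shows that a $(b_1,b_3)$-line separates $K$ from $\xi_2$. A $b_2$-ray from $x\in K$ meets this line at some $p$, and
\[ b_1(x)-b_2(x)\leq b_1(p)-b_2(p)=c(b_1,b_3)-b_3(p)-b_2(p)\leq c(b_1,b_3)-c(b_2,b_3).\qedhere \]
\end{proof}

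\begin{prop}\label{horo}
Let $d_0\in\Mcat$ and $d\in\Mlip$ satisfy $l_d=l_{d_0}$. Then any two horofunctions of $d$ at the same point differ by a constant. One can choose horofunctions $b_\xi$ for $d$ and $b_\xi^0$ for $d_0$, continuous on $\tilde S\times\partial$, such that
\[ \min(b_\xi+b_\eta)=\min(b^0_\xi+b^0_\eta)\quad\text{for all }\xi\neq\eta, \]
and such that $(x,\xi)\mapsto b_\xi(x)-b_\xi^0(x)$ is $\Gamma$-invariant.
\end{prop}

\begin{proof}
Let $D\subset\partial$ be the set of points at which the horofunction of $d$ is unique up to a constant. If $\xi\notin D$, there are points $x,x'$ in a fixed countable dense set and a rational $s$ such that $b(x)-b(x')<s$ for one horofunction $b$ at $\xi$ and $b(x)-b(x')>s$ for another. By Lemma \ref{cross}(b), a given triple $(x,x',s)$ serves at most three points $\xi$. So $\partial\setminus D$ is countable.

For $\xi\in D$, normalize $b_\xi(o)=0$. By Arzel\`a--Ascoli, $d(\cdot,z)-d(o,z)\to b_\xi$ as $z\to\xi$. Write $c(\xi,\eta)=c(b_\xi,b_\eta)$. Define $b^0$ and $c^0$ in the same way for $d_0$. By (C4) they are defined and continuous for all $\xi\neq\eta$.

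Put $|\gamma|=d(o,\gamma o)$ and $\tau(\gamma)=\lim|\gamma^k|/k$. Since $k\tau(\gamma)\leq l_d(\gamma^k)\leq|\gamma^k|$, the function $\tau$ is determined by $l_d$. Suppose that $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\eta$, where $\xi\neq\eta$ lie in $D$. Then $\gamma_n\to\xi$ locally uniformly on the closed disc minus $\eta$, and $\gamma_n^{-1}\to\eta$ locally uniformly on the closed disc minus $\xi$. In particular $\gamma_n^{-k}o\to\eta$ uniformly in $k\geq1$. By \eqref{cdef},
\[ |\gamma_n^{k+1}|-|\gamma_n^k|-|\gamma_n|=d(\gamma_n^{-k}o,\gamma_no)-d(\gamma_n^{-k}o,o)-d(o,\gamma_no)\to c(\xi,\eta) \]
uniformly in $k$. Averaging over $k$ gives $\tau(\gamma_n)-|\gamma_n|\to c(\xi,\eta)$.

Pairs of fixed points of elements of $\Gamma$ are dense in $\partial\times\partial$. So for distinct $\xi_1,\dots,\xi_4\in D$ we can choose $\alpha_n,\gamma_n\in\Gamma$ such that $\alpha_no$, $\alpha_n^{-1}o$, $\gamma_no$, $\gamma_n^{-1}o$ tend to $\xi_1,\xi_2,\xi_3,\xi_4$. Then $\alpha_n\gamma_no\to\xi_1$ and $(\alpha_n\gamma_n)^{-1}o\to\xi_4$, while $|\alpha_n\gamma_n|-|\alpha_n|-|\gamma_n|\to c(\xi_2,\xi_3)$. Hence
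\begin{equation}\label{cr}
\tau(\alpha_n\gamma_n)-\tau(\alpha_n)-\tau(\gamma_n)\to c(\xi_1,\xi_4)+c(\xi_2,\xi_3)-c(\xi_1,\xi_2)-c(\xi_3,\xi_4).
\end{equation}
The same holds for $d_0$. So the right side of \eqref{cr} is unchanged when $c$ is replaced by $c^0$.

Next let $b$ be a horofunction of $d$ at an arbitrary point $\xi$, and let $K$ be compact. In the arc $U$ given by Lemma \ref{cross}(c), take $\eta'<\zeta'<\xi<\zeta<\eta$ with $\eta',\zeta',\zeta,\eta\in D$. On $K$ we have
\[ c(\zeta,\eta)-c(b,b_\eta)\leq b_\zeta-b\leq c(\zeta,\eta')-c(b,b_{\eta'}). \]
By Lemma \ref{cross}(a), $c(b,b_\eta)-c(b,b_{\eta'})\leq c(\zeta',\eta)-c(\zeta',\eta')$. So the oscillation of $b_\zeta-b$ on $K$ is at most
\[ c(\zeta,\eta')+c(\zeta',\eta)-c(\zeta,\eta)-c(\zeta',\eta'). \]
We may replace $c$ by $c^0$ in this expression, so it tends to $0$ as $\zeta,\zeta'\to\xi$. The bound does not involve $b$. Thus $D=\partial$, and it follows that $b$ and $c$ are continuous.

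Put $\Delta=c-c^0$. By \eqref{cr}, the number $k(\xi)=\frac12(\Delta(\xi,\eta)+\Delta(\xi,\zeta)-\Delta(\eta,\zeta))$ does not depend on the distinct points $\eta,\zeta\neq\xi$. So $k$ is continuous and $\Delta(\xi,\eta)=k(\xi)+k(\eta)$. Replacing $b_\xi$ by $b_\xi-k(\xi)$ gives $c=c^0$.

Finally, $b_{\gamma\xi}\circ\gamma-b_\xi$ is constant, so $b_\xi(x)+b_\eta(x)-c(\xi,\eta)$ is a $\Gamma$-invariant function of $(x,\xi,\eta)$. The same is true for $d_0$. With $u=b-b^0$, it follows that $u_\xi+u_\eta$ is invariant. Writing $2u_\xi=(u_\xi+u_\eta)+(u_\xi+u_\zeta)-(u_\eta+u_\zeta)$ shows that $u$ is invariant.
\end{proof}

For the rest of the paper $d$, $d_0$, $b$ and $b^0$ are as in Proposition \ref{horo}, and $c(\xi,\eta)$ is the common minimum. The index $0$ marks objects attached to $d_0$. Anything we prove about $d$ also applies to $d_0$, on taking $d=d_0$.

\begin{defn}
Let $w_{\xi\eta}=b_\xi+b_\eta-c(\xi,\eta)\geq0$. We say that the pair $(\xi,\eta)$ \emph{passes through} $x$ for $d$ if $w_{\xi\eta}(x)=0$.
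\end{defn}

For $d_0$ this holds exactly when $x$ lies on a line from $\eta$ to $\xi$.

\section{Area}\label{sec:area}

Fix a countable, dense, $\Gamma$-invariant set $Q\subset\partial$, and finite sets $Q_n$ increasing to $Q$. Call $x$ \emph{generic} if \eqref{kirch} holds at $x$ and every $b_\xi$ with $\xi\in Q$ is differentiable at $x$. Almost every point is generic. At such a point put $\beta_\xi=db_\xi(x)$. Since $b_\xi$ is $1$-Lipschitz and there is a $b_\xi$-ray from $x$, the covector $\beta_\xi$ lies on the boundary of the dual unit ball $B_x^*$.

List $Q_n$ counterclockwise as $\xi_1,\dots,\xi_m$, with indices modulo $m$. For families of $1$-forms $a_\xi$ and $a'_\xi$, set
\[ q_n(a,a')=\frac14\sum_ia_{\xi_i}\wedge(a'_{\xi_{i+1}}-a'_{\xi_{i-1}}). \]
This is symmetric and bilinear. At a generic point, $q_n(\beta,\beta)$ is the signed area enclosed by the closed polygon $\Pi_n$ in $T^*_x\tilde S$ with vertices $\beta_{\xi_1},\dots,\beta_{\xi_m}$. Differentiating Lemma \ref{cross}(b) at $x$ shows that
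\begin{equation}\label{twice}
\Pi_n\text{ crosses each straight line avoiding its vertices at most twice.}
\end{equation}
Consequently the length of $\Pi_n$ is bounded, uniformly in $n$ and locally uniformly in $x$, and its winding numbers are at most $1$ in absolute value. The Blaschke--Santal\'o inequality says that $|B_x||B_x^*|\leq\pi^2$, with equality only for ellipses. Therefore
\begin{equation}\label{santalo}
q_n(\beta,\beta)\leq|B_x^*|\,dx\leq\pi\,dA.
\end{equation}

When $N_x$ is Euclidean, we use it to identify vectors with covectors. We write $e(t)$ for the unit vector at angle $t$ from a fixed measurable $\Gamma$-invariant vector field. We identify $\partial$ with $\R/2\pi\mathbb Z$, and call $\phi:\R\to\R$ a \emph{monotone circle map} if it is nondecreasing and $\phi(\xi+2\pi)=\phi(\xi)+2\pi$.

\begin{defn}
A generic point $x$ is \emph{round} if $N_x$ is Euclidean, every $b_\xi$ with $\xi\in\partial$ is differentiable at $x$, and $db_\xi(x)=-e(\phi_x(\xi))$ for a continuous monotone circle map $\phi_x$.
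\end{defn}

Suppose that $N_x$ is Euclidean and $db_\xi(x)=-e(t)$. Then \eqref{kirch} shows that every $b_\xi$-ray from $x$ has initial velocity $e(t)$. In particular, at a round point $y$ of $d_0$ the space $\Sigma_y$ is the unit circle of the tangent norm, and $\xi$ is seen in the direction $\phi^0_y(\xi)$. Note also that $q_n(\beta,\beta)\to\pi\,dA$ at a round point.

\begin{lem}\label{round}
Let $x$ be generic. Suppose that $N_x$ is Euclidean and that $\{\beta_\xi:\xi\in Q\}$ is dense in the unit circle. Then $\xi\mapsto\beta_\xi$ either weakly preserves or weakly reverses cyclic order. In the first case $x$ is round.
\end{lem}

\begin{proof}
The vertices of $\Pi_n$ lie on a circle. Any one of them, and any two which are neighbors on the circle, can be cut off from the rest by a line. So by \eqref{twice}, for large $n$ the polygon $\Pi_n$ runs once around its convex hull, possibly pausing at vertices. This proves the first statement. If order is preserved, density gives a continuous monotone circle map $\phi_x$ with $\beta_\xi=-e(\phi_x(\xi))$ on $Q$.

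It remains to differentiate $b_\eta$ for an arbitrary $\eta\in\partial$. Let $x_n=x+t_nv_n$, where $t_n\downarrow0$ and $v_n$ tends to a unit vector $v$. Suppose that $(b_\eta(x_n)-b_\eta(x))/t_n\to a$, so that $|a|\leq1$. Put $g(\xi)=-\langle e(\phi_x(\xi)),v\rangle$, and suppose that $g(\eta)<a'<a$. Choose a short arc around $\eta$, with endpoints $\xi_1,\xi_3\in Q$, on which $g<a'$. As $\max g=1$, there is a point $\xi_4\in Q$ outside this arc with $g(\xi_4)>a'$. For large $n$, the four points $\xi_1,\eta,\xi_3,\xi_4$ then violate Lemma \ref{cross}(b) for the pair $x,x_n$. The case $g(\eta)>a$ is symmetric. So $a=g(\eta)$.
\end{proof}

\begin{lem}\label{ug}
If $d\in\Mncp$, then almost every point is round for $d$. In particular, almost every point is round for $d_0$.
\end{lem}

\begin{proof}
Segments are unique, so they depend continuously on their endpoints. Let $x\neq x'$. Every large circle around $x$ contains a point $z$ with $x\in[x',z]$, since otherwise the circle could be contracted to $x'$ in the complement of $x$. Letting $z$ tend to $\partial$ along a subsequence, we find $\xi$ with $b_\xi(x')-b_\xi(x)=d(x,x')$. By continuity,
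\[ d(x,x')=\sup_{\xi\in Q}\big(b_\xi(x')-b_\xi(x)\big). \]

Fix $v\in\mathbb Q^2$ and let $g=\sup_{\xi\in Q}db_\xi(v)$. For almost every $x$ and all small $t>0$ we get $d(x,x+tv)\leq\int_0^tg(x+sv)\,ds$. By Lebesgue's differentiation theorem, $N_x(v)\leq g(x)$ almost everywhere. So at almost every $x$ the covectors $\beta_\xi$ are dense in the unit circle.

Three rays from $x$ with distinct initial velocities meet only at $x$, by uniqueness of segments. Their endpoints therefore have the same cyclic order as their velocities. Now apply Lemma \ref{round}.
\end{proof}

Call a function $u$ on $\tilde S\times\partial$ \emph{admissible} if it is continuous and $\Gamma$-invariant, and the functions $u_\xi$ are uniformly Lipschitz. Fix a smooth, compactly supported $\chi\geq0$ on $\tilde S$ with $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$.

\begin{lem}\label{stokes}
If $u$ is admissible, then $\int\chi\,q_n(du,\beta)\to0$.
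\end{lem}

\begin{proof}
By Stokes' theorem for Lipschitz functions, the integral equals $-\int d\chi\wedge\lambda_n$, where $\lambda_n=\frac14\sum u_{\xi_i}(\beta_{\xi_{i+1}}-\beta_{\xi_{i-1}})$. At a generic point, $u$ is continuous in $\xi$ and $\beta$ has bounded variation on $Q$. So $\lambda_n$ converges, boundedly on the support of $\chi$, to the Stieltjes integral $\lambda=\frac12\oint u_\xi\,d_\xi\beta_\xi$. This limit does not depend on the exhaustion $(Q_n)$, so it is a $\Gamma$-invariant $1$-form. Since $\sum_\gamma\gamma^*d\chi=0$, we get $\int d\chi\wedge\lambda=0$.
\end{proof}

\begin{prop}\label{area}
$\Area(d)\geq\Area(d_0)$, with equality if and only if almost every point is round for $d$.
\end{prop}

\begin{proof}
The function $u=b-b^0$ is admissible, and
\[ q_n(\beta,\beta)-q_n(\beta^0,\beta^0)=q_n(du,\beta)+q_n(du,\beta^0). \]
By Lemmas \ref{ug} and \ref{stokes}, $\int\chi\,q_n(\beta,\beta)\to\pi\Area(d_0)$. The inequality now follows from \eqref{santalo}, and equality holds if almost every point is round.

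Conversely, suppose that the areas are equal. Along a subsequence, $q_n(\beta,\beta)\to\pi\,dA$ almost everywhere on $\{\chi>0\}$. Where this happens, $B_x$ is an ellipse, the $\beta_\xi$ are dense in the unit circle, and $\Pi_n$ is positively oriented. Such a point is round by Lemma \ref{round}, and roundness is $\Gamma$-invariant.
\end{proof}

From now on we assume that $\Area(d)=\Area(d_0)$, so that almost every point is round for both metrics. The next lemma will be used twice.

\begin{lem}\label{rigid}
Let $u$ be admissible. Suppose that for almost every $x$ there is a monotone circle map $\psi_x$, not necessarily continuous, such that $d(b_\xi+u_\xi)(x)=-e(\psi_x(\xi))$ for all $\xi\in Q$. Then $u$ is constant.
\end{lem}

\begin{proof}
At almost every $x$, the Riemann--Stieltjes sums $q_n(du,\beta)=q_n(d(b+u),\beta)-q_n(\beta,\beta)$ converge to
\[ \Big(\frac12\oint\big(\cos(\psi_x-\phi_x)-1\big)\,d\phi_x\Big)\,dA, \]
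and the convergence is locally bounded. By Lemma \ref{stokes}, for almost every $x$ we have $\psi_x\equiv\phi_x$ modulo $2\pi$ on a set of full $d\phi_x$-measure.

Given $\xi$ and $0<\epsilon<2\pi$, this set contains points $\xi'<\xi<\xi''$ with $0<\phi_x(\xi'')-\phi_x(\xi')<\epsilon$. The increment $\psi_x(\xi'')-\psi_x(\xi')$ lies in $[0,2\pi]$, so it equals that of $\phi_x$. By monotonicity, $\psi_x(\xi)$ is within $\epsilon$ of $\phi_x(\xi)$ modulo $2\pi$. Thus $\psi_x\equiv\phi_x$ everywhere.

It follows that $u_\xi$ is constant on $\tilde S$ for $\xi\in Q$, and hence for all $\xi$. Finally, a continuous $\Gamma$-invariant function on $\partial$ is constant.
\end{proof}

\begin{prop}\label{tight}
For every $x\in\tilde S$ and $\xi\in\partial$ there is an $\eta$ such that $(\xi,\eta)$ passes through $x$ for $d$.
\end{prop}

\begin{proof}
Each $b_\xi$ is unbounded below and $b$ is continuous, so $c\to-\infty$ at the diagonal. We may therefore define
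\[ b_\xi^*(x)=\max_{\xi<\eta<\xi+2\pi}\big(c(\xi,\eta)-b_\eta(x)\big), \]
and $u_\xi=b^*_\xi-b_\xi=-\min_\eta w_{\xi\eta}$ is admissible. Let $\eta_x(\xi)$ be the least maximizer.

We claim that $\eta_x$ is nondecreasing. Suppose that $\xi<\xi'$ but $\eta'=\eta_x(\xi')<\eta=\eta_x(\xi)$. Then $\xi<\xi'<\eta'<\eta<\xi+2\pi$, and Lemma \ref{cross}(a) gives
\[ c(\xi,\eta')-c(\xi,\eta)\geq c(\xi',\eta')-c(\xi',\eta)\geq b_{\eta'}(x)-b_\eta(x). \]
So $\eta'$ is a smaller maximizer for $\xi$, a contradiction.

At a round point where $b_\xi^*$ is differentiable, $db_\xi^*=-db_{\eta_x(\xi)}=-e(\phi_x(\eta_x(\xi))-\pi)$. By Lemma \ref{rigid}, $u$ is constant. It vanishes at $(x,\xi)$ when $x$ lies on a $(b_\xi,b_\eta)$-line, so $u=0$.
\end{proof}

\section{The Liouville measure on crossing pairs}\label{sec:liou}

Let $x$ be round. If $(\xi,\eta)$ passes through $x$, then $dw_{\xi\eta}(x)=0$, so $\phi_x(\eta)\equiv\phi_x(\xi)+\pi$. Call an angle $t$ \emph{simple} at $x$ if $\phi_x^{-1}(t)$ and $\phi_x^{-1}(t+\pi)$ are single points, and in that case put
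\[ \ell(x,t)=\big(\phi_x^{-1}(t),\ \phi_x^{-1}(t+\pi)\big)\in\partial\times\partial. \]
All but countably many angles are simple. By Proposition \ref{tight}, $\ell(x,t)$ passes through $x$.

\begin{defn}
Let $\mathcal C$ be the set of pairs $((\xi_1,\eta_1),(\xi_2,\eta_2))$ such that $\xi_1,\xi_2,\eta_1,\eta_2$ are distinct and in counterclockwise order. Let $M$ be the measure on $\mathcal C$ which is the image of $\sin\theta\,d\theta\,dt\,dA(x)$ under
\[ \tilde S\times[0,2\pi)\times(0,\pi)\ni(x,t,\theta)\longmapsto\big(\ell(x,t),\ell(x,t+\theta)\big). \]
\end{defn}

For a smooth negatively curved metric, $M$ is a multiple of the square of the Liouville current. We compute it directly from $c$.

\begin{prop}\label{pair}
$M=M_0$.
\end{prop}

\begin{proof}
For each $\xi<\eta<\xi+2\pi$ choose a $(b_\xi,b_\eta)$-line $m$. Its \emph{left} side is the one adjacent to the arc $(\xi,\eta)$. Define a Lipschitz function $s_{\xi\eta}$ to be $w_{\xi\eta}$ on the left of $m$ and $-w_{\xi\eta}$ on the right. At a round point $x$ put $a=\phi_x(\xi)$ and $a'=\phi_x(\eta)-\pi$, so that $dw_{\xi\eta}=e(a')-e(a)$. We claim that
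\begin{equation}\label{ds}
ds_{\xi\eta}=e(\max(a,a'))-e(\min(a,a'))=\int_\R\big|1_{t>a}-1_{t>a'}\big|\,e(t+\tfrac\pi2)\,dt.
\end{equation}

This is clear if $a=a'$. Suppose that $a<a'$. Then $w_{\xi\eta}(x)>0$, and we must show that $x$ is on the left of $m$. Choose a simple $t\in(a,a')$. Both points of $\ell(x,t)$ lie in the arc $(\xi,\eta)$, and some line through $x$ joins them. If $x$ were on the right of $m$, this line would meet $m$ before and after $x$. Then $x$ would lie on a segment joining two points of $m$. Along any such segment $b_\xi$ and $b_\eta$ change at unit speed in opposite directions, so $w_{\xi\eta}(x)=0$, a contradiction. The case $a>a'$ is symmetric. This proves \eqref{ds}.

Let $P=[\xi,\xi']\times[\eta,\eta']$, where $\xi<\xi'<\eta<\eta'<\xi+2\pi$, and put
\begin{align*}
L(P)&=c(\xi,\eta)+c(\xi',\eta')-c(\xi,\eta')-c(\xi',\eta),\\
F_P&=\tfrac12\big(s_{\xi\eta'}+s_{\xi'\eta}-s_{\xi\eta}-s_{\xi'\eta'}\big).
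\end{align*}
The horofunctions cancel on the left of all four lines, where $F_P=L(P)/2$. Likewise $F_P=-L(P)/2$ on the right of all four. Substituting $|1_{t>a}-1_{t>a'}|=1_{t>a}+1_{t>a'}-2\cdot1_{t>a}1_{t>a'}$ in \eqref{ds} gives
\begin{equation}\label{dF}
dF_P(x)=\int_0^{2\pi}1_P(\ell(x,t))\,e(t+\tfrac\pi2)\,dt.
\end{equation}

Now let $P_i=I_i\times J_i$ for $i=1,2$, where $I_1,I_2,J_1,J_2$ are disjoint closed arcs in counterclockwise order. By \eqref{dF},
\[ M(P_1\times P_2)=\int_{\tilde S}dF_{P_1}\wedge dF_{P_2}. \]
Near each point of $\partial$ at least one of the two functions is constant, so the integrand has compact support. By Stokes' theorem, the integral equals $\oint F_{P_1}dF_{P_2}$ over a circle close to $\partial$. On this circle $F_{P_2}$ varies only near $I_2$ and $J_2$. It changes by $L(P_2)$ near $I_2$, where $F_{P_1}=L(P_1)/2$, and by $-L(P_2)$ near $J_2$, where $F_{P_1}=-L(P_1)/2$. Hence
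\[ M(P_1\times P_2)=L(P_1)L(P_2). \]
The right side depends only on $c$, so the same formula holds for $M_0$. The boundaries of these boxes are null for both measures, and the values on such boxes determine a measure on $\mathcal C$.
\end{proof}

\section{Angle correspondence}\label{sec:angles}

We first show that the flat strips of $d_0$ are negligible. For finitely many cone points this is proved in \cite[\S2]{Con}, following Cao and Xavier. Our proof also rests on the overlap of nearby strips. We need no such statement for $d$.

\begin{lem}\label{strips}
Let $y$ be round for $d_0$. For almost every $t$, only one $d_0$-line joins the two points of $\ell_0(y,t)$.
\end{lem}

\begin{proof}
Suppose not. Then there are $\epsilon>0$ and a set $T$ of simple angles, of positive outer measure, such that for $t\in T$ the line through $y$ in the direction $t$ bounds a flat strip of width $\epsilon$. By symmetry we may assume that the strip is always on the left.

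For simple $t$, let $r_t$ be the unique ray from $y$ in the direction $t$. Let $t<t'$ be in $T$, with $t'-t<\pi/2$. The straight segment which leaves $y$ at angle $t'-t$ inside the strip of $t$ extends to a ray, and this ray must be $r_{t'}$. Hence
\[ d_0(r_t(R),r_{t'}(R))\leq R(t'-t)\quad\text{whenever }R(t'-t)\leq\epsilon. \]

Fix $k>0$. For all large $R$, near a density point of $T$ we can find $t_0<\dots<t_j$ in $T$, with steps at most $\epsilon/R$ and with $k\leq R(t_j-t_0)\leq2k$. So $d_0(r_{t_0}(R),r_{t_j}(R))\leq2k$. Triangles are $\delta$-slim for some $\delta$, so for large $R$ the points $r_{t_0}(R/2)$ and $r_{t_j}(R/2)$ are at most $2\delta$ apart. By the CAT(0) inequality, they are at least $R\sin(k/2R)\geq k/4$ apart. This is impossible if $k>8\delta$.
\end{proof}

Let $\mathcal C_0\subset\mathcal C$ consist of those $(\ell_0(y,t),\ell_0(y,t+\theta))$ for which each of the two pairs is joined by only one $d_0$-line. Here $y$ ranges over an invariant Borel set of round points of full measure. The two lines meet only at $y$, so $y$ and $\theta$ are determined by the element of $\mathcal C_0$. We write $\theta=\Theta(\cdot)$. By the Lusin--Souslin theorem $\Theta$ is a Borel function, and it is $\Gamma$-invariant. By Lemma \ref{strips}, $\mathcal C_0$ has full measure for $M_0=M$. So
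\[ \theta'(x,t,\theta)=\Theta\big(\ell(x,t),\ell(x,t+\theta)\big) \]
is defined for almost all $(x,t,\theta)$. It is the $d_0$-angle between the lines corresponding to two $d$-lines which cross at angle $\theta$.

\begin{prop}\label{angles}
$\theta'(x,t,\theta)=\theta$ almost everywhere.
\end{prop}

\begin{proof}
We claim that for almost all $(x,t)$ and almost all positive $\theta_1,\theta_2,\theta_3$ with sum $\pi$,
\begin{equation}\label{tri}
\theta'(x,t,\theta_1)+\theta'(x,t+\theta_1,\theta_2)+\theta'(x,t+\theta_1+\theta_2,\theta_3)\leq\pi.
\end{equation}
Let $(\xi_i,\eta_i)$, for $i=1,2,3$, be the pairs through $x$ in the directions $t$, $t+\theta_1$ and $t+\theta_1+\theta_2$. Their counterclockwise order is $\xi_1,\xi_2,\xi_3,\eta_1,\eta_2,\eta_3$. For almost every choice, they are joined by unique $d_0$-lines $m_i$, and $m_i\cap m_j$ is a single round point $y_{ij}$.

If $y_{12}=y_{23}$, the lines are concurrent and equality holds in \eqref{tri}. Otherwise, reversing all three lines if necessary, assume that $y_{12}$ lies between $\eta_2$ and $y_{23}$ on $m_2$. The rays $[y_{12},\xi_1)$ and $[y_{23},\eta_3)$ lie on the same side of $m_2$, and their ends are linked on the boundary of that side. So they meet at $y_{13}$. The triangle $y_{12}y_{23}y_{13}$ therefore has angles $\angle_{y_{12}}(\xi_1,\xi_2)$, $\angle_{y_{23}}(\eta_2,\eta_3)$ and $\angle_{y_{13}}(\xi_3,\eta_1)$. These are the three terms in \eqref{tri}, and the claim follows from (C3).

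Put $E(\theta)=\int_S\int_0^{2\pi}(\theta'(x,t,\theta)-\theta)\,dt\,dA$. By \eqref{tri}, $E(\theta_1)+E(\theta_2)+E(\theta_3)\leq0$ almost everywhere. Multiply by $\sin\theta_1\sin\theta_2\sin\theta_3$ and integrate over the simplex. By symmetry we obtain $\int_0^\pi E(\theta)W(\theta)\sin\theta\,d\theta\leq0$, where
\[ W(\theta)=\int_0^{\pi-\theta}\sin s\,\sin(\theta+s)\,ds=\tfrac12\big((\pi-\theta)\cos\theta+\sin\theta\big). \]
Since $\theta'(x,t+\theta,\pi-\theta)=\pi-\theta'(x,t,\theta)$, we have $E(\pi-\theta)=-E(\theta)$. Also $W(\theta)-W(\pi-\theta)=\frac\pi2\cos\theta$. Hence
\begin{equation}\label{Eineq}
\int_0^\pi E(\theta)\cos\theta\sin\theta\,d\theta\leq0.
\end{equation}

Next integrate $\sin\Theta$ over a fundamental domain for the action of $\Gamma$ on $\mathcal C$, first against $M$ and then against $M_0$. Since $M=M_0$ and the areas are equal, this gives
\[ \int_S\int_0^{2\pi}\!\!\int_0^\pi(\sin\theta'-\sin\theta)\sin\theta\,d\theta\,dt\,dA=0. \]
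Combining this with \eqref{Eineq}, we get
\[ \int_S\int_0^{2\pi}\!\!\int_0^\pi\big(\sin\theta+(\theta'-\theta)\cos\theta-\sin\theta'\big)\sin\theta\,d\theta\,dt\,dA\leq0. \]
The sine is strictly concave on $[0,\pi]$, so the integrand is positive wherever $\theta'\neq\theta$.
\end{proof}

The lines we will need in \S\ref{sec:isom} are not typical ones. The next result extends the correspondence to them. At a round point $x$, write $\angle_x(\xi,\xi')$ for the angle between $e(\phi_x(\xi))$ and $e(\phi_x(\xi'))$.

\begin{prop}\label{common}
For almost every $x$ the following holds. If $y$ is round for $d_0$, and the pairs $(\xi_1,\eta_1)$ and $(\xi_2,\eta_2)$ pass through $x$ for $d$ and through $y$ for $d_0$, then $\angle^0_y(\xi_1,\xi_2)=\angle_x(\xi_1,\xi_2)$.
\end{prop}

\begin{proof}
Let $x$ be a round point at which $\theta'(x,t,\theta)=\theta$ for almost all $(t,\theta)$. It suffices to prove $\angle^0_y\leq\angle_x$, since reversing the second pair replaces both angles by their supplements. We may assume that $\angle_x(\xi_1,\xi_2)<\pi$.

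Choose $t$, and $\theta<\pi$ arbitrarily close to $\angle_x(\xi_1,\xi_2)$, so that $\theta'(x,t,\theta)=\theta$ and both $\phi_x(\xi_i)$ lie in $(t,t+\theta)$. Let $\zeta_1<\zeta_2<\zeta_3<\zeta_4$ be the points at which $\phi_x$ takes the values $t$, $t+\theta$, $t+\pi$, $t+\theta+\pi$. Then $\xi_i\in(\zeta_1,\zeta_2)$ and $\eta_i\in(\zeta_3,\zeta_4)$. By the definition of $\theta'$, there is a round point $z$ of $d_0$ such that the $\zeta_j$ are the only points at which $\phi^0_z$ takes the values $t'$, $t'+\theta$, $t'+\pi$, $t'+\theta+\pi$, for some $t'$.

Let $\sigma$ be a $d_0$-line through $z$ and $y$, running from $\sigma^-$ to $\sigma^+$, on which $y$ does not precede $z$. Change the origins of the angles at $y$ and $z$ so that $\phi^0_y$ and $\phi^0_z$ both equal $0$ at $\sigma^+$ and $\pi$ at $\sigma^-$. Since $b^0_\zeta$ is convex along $\sigma$,
\[ -\cos\phi^0_z(\zeta)\leq-\cos\phi^0_y(\zeta)\quad\text{for all }\zeta. \]
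So the periodic function $g=\phi^0_y-\phi^0_z$ is nonnegative on the arc $[\sigma^+,\sigma^-]$ and nonpositive on the complementary closed arc. Each of $\{\zeta_1,\zeta_3\}$ and $\{\zeta_2,\zeta_4\}$ meets both arcs. Thus $\max(g(\zeta_1),g(\zeta_3))\geq0\geq\min(g(\zeta_2),g(\zeta_4))$.

Finally, $\phi^0_y$ is monotone and $\phi^0_y(\eta_i)=\phi^0_y(\xi_i)+\pi$, so
\[ t'+\max(g(\zeta_1),g(\zeta_3))\leq\phi^0_y(\xi_i)\leq t'+\theta+\min(g(\zeta_2),g(\zeta_4)). \]
Both $\phi_y^0(\xi_i)$ therefore lie in $[t',t'+\theta]$, and $\angle_y^0(\xi_1,\xi_2)\leq\theta$.
\end{proof}

\section{Circumcenters}\label{sec:circ}

For $x,y\in\tilde S$, put
\[ h_{x,y}(\xi)=b^0_\xi(y)-b_\xi(x),\qquad f_x(y)=\max_\xi h_{x,y}(\xi),\qquad\rho(x)=\min_yf_x(y). \]
The minimum exists because $f_x(y)-d_0(o,y)$ is bounded below, as one sees by extending $[y,o]$ to a ray. All three functions are $\Gamma$-invariant by Proposition \ref{horo}, and they are $1$-Lipschitz in $x$ with respect to $d$.

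\begin{lem}\label{maxmin}
For all $x$ and $y$ we have $\min h_{x,y}=-\max h_{x,y}$. If $\xi$ maximizes $h_{x,y}$ and $(\xi,\eta)$ passes through $y$ for $d_0$, then $(\xi,\eta)$ passes through $x$ for $d$, and $\eta$ minimizes $h_{x,y}$.
\end{lem}

\begin{proof}
Write $h=h_{x,y}$. We have $h(\xi)+h(\eta)=w^0_{\xi\eta}(y)-w_{\xi\eta}(x)$. By Proposition \ref{tight}, a minimizer of $h$ belongs to a pair through $x$. So $\max h+\min h\geq0$. For $(\xi,\eta)$ as in the statement, which exists by (C3),
\[ 0\leq\max h+\min h\leq h(\xi)+h(\eta)=-w_{\xi\eta}(x)\leq0.\qedhere \]
\end{proof}

In particular $\rho\geq0$. The next lemma says that the minimum of $f_x$ is sharp.

\begin{lem}\label{sharp}
Let $y$ minimize $f_x$. There is a $\kappa=\kappa(x)>0$ such that for every $v\in\Sigma_y$, some maximizer $\xi$ of $h_{x,y}$ satisfies $\cos\angle^0_y(v,\xi)\leq-\kappa$. Consequently,
\begin{equation}\label{cone}
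f_x(y')\geq\rho(x)+\kappa\,d_0(y,y')\quad\text{for all }y'.
\end{equation}
\end{lem}

\begin{proof}
The map $\partial\to\Sigma_y$ is continuous with dense image, so it is onto. Let $V\subset\Sigma_y$ be the compact set of directions of maximizers. If $\rho(x)=0$, then $h_{x,y}\equiv0$ by Lemma \ref{maxmin}, so $V=\Sigma_y$ and we may take $\kappa=1$. Assume that $\rho(x)>0$.

No two points of $V$ make an angle $\pi$. Otherwise two maximizers would form a pair through $y$, and by Lemma \ref{maxmin} one of them would also be a minimizer.

Next, $V$ lies in no open ball of radius $\pi/2$. Suppose that it does, and let $\sigma$ be a ray from $y$ whose direction is the center of the ball. For each $\xi$ there is an $s>0$ with $h_{x,\sigma(s)}(\xi)<\rho(x)$. This follows from (C4) if $\xi$ is a maximizer, and from continuity if it is not. The inequality persists for nearby $\xi$ and, by convexity, for all smaller $s>0$. By compactness of $\partial$ we get $f_x(\sigma(s))<\rho(x)$ for small $s$, which is absurd.

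By (C2), a closed ball of radius $\pi/2$ in $\Sigma_y$ is an arc whose endpoints make an angle $\pi$. If it contained $V$, then $V$ would miss one endpoint, and moving the center slightly would put $V$ in an open ball of radius $\pi/2$. So every $v$ makes an angle greater than $\pi/2$ with some point of $V$. Compactness of $\Sigma_y$ now gives $\kappa$.

For \eqref{cone}, let $v$ be the direction of $[y,y']$ and use the convexity of $b^0_\xi$.
\end{proof}

\begin{defn}
The \emph{circumcenter} $Y(x)$ is the point at which $f_x$ attains its minimum. It is unique by \eqref{cone}.
\end{defn}

The map $Y:\tilde S\to\tilde S$ is $\Gamma$-equivariant. Since $f_x(Y(x'))\leq\rho(x')+d(x,x')\leq\rho(x)+2d(x,x')$, inequality \eqref{cone} gives
\begin{equation}\label{ptlip}
d_0(Y(x),Y(x'))\leq\frac{2}{\kappa(x)}\,d(x,x')\quad\text{for all }x,x'.
\end{equation}
So $Y$ is continuous. It descends to a map $S\to S$, also denoted $Y$, which is homotopic to the identity and hence onto. By \eqref{ptlip}, $\tilde S$ is a countable union of closed sets on each of which $Y$ is Lipschitz. Therefore $Y$ is differentiable almost everywhere, by Stepanov's theorem, and the area formula holds for it \cite[3.1.9, 3.2.5]{Fed}.

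\section{Building the isometry}\label{sec:isom}

\begin{prop}\label{diff}
For almost every $x$, the point $Y(x)$ is round for $d_0$, and $dY_x$ is an orientation-preserving isometry between the tangent norms of $d$ at $x$ and of $d_0$ at $Y(x)$.
\end{prop}

\begin{proof}
Let $Z$ be the set of points at which $dY$ exists and is invertible. By the area formula, $Y(x)$ is round for $d_0$ for almost every $x\in Z$. Fix such an $x$ which is round for $d$, satisfies Proposition \ref{common}, and is a point of differentiability of $\rho$. Put $y=Y(x)$.

For each maximizer $\xi$ of $h_{x,y}$, let $e_\xi$ and $e^0_\xi$ be the unit vectors pointing to $\xi$ at $x$ and at $y$. By Lemma \ref{sharp}, the convex hull of the $e^0_\xi$ contains $0$ in its interior. By Lemma \ref{maxmin}, each maximizer belongs to a pair which passes through $x$ for $d$ and through $y$ for $d_0$. So by Proposition \ref{common}, the families $(e_\xi)$ and $(e^0_\xi)$ have the same inner products. There is thus a linear isometry $O$ with $Oe_\xi=e^0_\xi$ for all maximizers. It preserves orientation, since at least three of these vectors are distinct and both $\phi_x$ and $\phi^0_y$ respect cyclic order.

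For each maximizer $\xi$, the function $\rho-b^0_\xi\circ Y+b_\xi$ is nonnegative and vanishes at $x$. Differentiating it in a direction $v$ gives
\[ d\rho_x(v)=\langle e_\xi,v\rangle-\langle e^0_\xi,dY_xv\rangle=\langle e^0_\xi,\,Ov-dY_xv\rangle. \]
The left side does not depend on $\xi$, and the vectors $e^0_\xi$ do not lie on an affine line. So $dY_x=O$.

The Jacobian of $Y$ with respect to $dA$ and $dA_0$ is therefore $1$ almost everywhere on $Z$, and $0$ almost everywhere off $Z$. Since $Y:S\to S$ is onto, the area formula gives
\[ \Area(d_0)\leq A(Z/\Gamma)\leq\Area(d)=\Area(d_0). \]
Hence $Z$ has full measure.
\end{proof}

\begin{prop}\label{buse}
$b_\xi=b^0_\xi\circ Y$ for every $\xi\in\partial$.
\end{prop}

\begin{proof}
First, $Y$ is Lipschitz. Indeed, \eqref{ptlip} shows that the area formula also applies to the restriction of $Y$ to any Euclidean segment in the disc. Along almost every segment parallel to a coordinate axis, the derivative of this restriction is bounded almost everywhere, by Proposition \ref{diff}, with a bound which is uniform on compact sets. By continuity $Y$ is locally Lipschitz, and by equivariance it is Lipschitz.

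So $u_\xi(x)=b^0_\xi(Y(x))-b_\xi(x)=h_{x,Y(x)}(\xi)$ is admissible. By Proposition \ref{diff}, at almost every $x$ we have $d(b^0_\xi\circ Y)=-e(\psi_x(\xi))$, where $\psi_x$ differs from $\phi^0_{Y(x)}$ by a constant. By Lemma \ref{rigid}, $u$ is constant. By Lemma \ref{maxmin}, the constant is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality is Proposition \ref{area}, and isometric metrics have equal areas. Suppose that the areas are equal. Since $d_0$-segments extend to rays, Proposition \ref{buse} gives
\[ d_0(Y(x),Y(x'))=\max_\xi\big(b^0_\xi(Y(x))-b^0_\xi(Y(x'))\big)=\max_\xi\big(b_\xi(x)-b_\xi(x')\big)\leq d(x,x'). \]
So $Y$ is $1$-Lipschitz.

Given $x$ and $y'$, extend $[Y(x),y']$ to a $d_0$-ray ending at $\xi$, and let $r$ be a $b_\xi$-ray from $x$. The path $Y\circ r$ is $1$-Lipschitz, and $b^0_\xi$ decreases along it at unit speed. By (C4) it is the $d_0$-ray from $Y(x)$ to $\xi$, so it contains $y'$. Thus $Y$ maps each closed $d$-ball about $x$ onto the closed $d_0$-ball of the same radius about $Y(x)$. The same is then true of $Y:S\to S$.

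Suppose that two distinct points of $S$ have the same image. Take disjoint balls $B$ and $B'$ of equal radius about them. Then $Y(B)=Y(B')$, so $Y(S\setminus B')=S$. A $1$-Lipschitz map does not increase Hausdorff measure, so $\Area(d_0)\leq\Area(d)-A(B')$, a contradiction.

Hence $Y:S\to S$ is a bijection taking balls onto balls of the same radius, that is, an isometry. It is homotopic to the identity, and homotopic homeomorphisms of $S$ are isotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ncp} and Corollary \ref{cat}]
If $d\in\Mncp$, then Lemma \ref{ug} and Proposition \ref{area} give $\Area(d)=\Area(d_0)$. Now apply Theorem \ref{main}. The corollary follows because $\Mcat\subset\Mncp$.
\end{proof}

Our argument uses the curvature bound on $d_0$ in an essential way, notably in \eqref{tri}. It does not treat two metrics which are both only assumed to have no conjugate points. It also uses equality of the spectra from Proposition \ref{horo} onward, and so leaves the following open.

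\begin{ques}
Does Theorem \ref{main}, including its equality case, hold under the weaker assumption $l_d\geq l_{d_0}$?
\end{ques}

\end{document}
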